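\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{introthm}{Theorem}
\newtheorem{introcor}[introthm]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\eps}{\varepsilon}
\newcommand{\bbZ}{\mathbb Z}
\newcommand{\bbQ}{\mathbb Q}
\newcommand{\bbR}{\mathbb R}
\newcommand{\bbC}{\mathbb C}
\newcommand{\siegel}{\mathfrak H}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\init}{in}

\title{Seshadri constants and volumes of\\ polarized abelian varieties}
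\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\setcounter{section}{-1}
\section{Introduction}

In this paper we study how close the Seshadri constant of a very general
abelian variety comes to its a priori upper bound. Let $(A,L)$ be a complex
polarized abelian variety of dimension $g\ge2$ and type $(d_1,\dots,d_g)$, so
that $L^g=g!\,d_1\cdots d_g$. If $\phi:\widetilde A\to A$ is the blow-up of
the origin and $E$ its exceptional divisor, then the \emph{Seshadri constant}
is
$$
   \eps(A,L)=\sup\{\,t\in\bbR\mid \phi^*L-tE\text{ is nef}\,\}.
$$
A nef class has non-negative top self-intersection, which gives the
\emph{volume bound} $\eps(A,L)^g\le L^g$. We call $L^g-\eps(A,L)^g$ the
\emph{defect} of $(A,L)$.

Lazarsfeld \cite{Laz96} bounded $\eps(A,L)$ from below by the minimal period
length, which Buser and Sarnak \cite{BS} had estimated for principal
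polarizations. Bauer \cite[Theorem 1]{Bau} extended their estimate to all
types and concluded that the very general $(A,L)$ satisfies
$$
   \eps(A,L)^g\ \ge\ \frac{2}{4^g}\,L^g. \eqno(B)
$$
For type $(1,\dots,1,d)$, Ito's results on basepoint-freeness thresholds
\cite{Ito1,Ito2} give $\eps(A,L)\ge\lfloor d^{1/g}\rfloor$, which is better
than $(B)$ for small $g$ and large $d$. Both bounds leave room for a defect
that grows linearly with $d$. The volume bound is known to be attained in two
neighbouring problems: for K\"ahler classes on complex tori without proper
subvarieties of positive dimension (see \cite{EV,LW}), and for sufficiently
many very general points on any polarized variety (OpenAI \cite{OAI}, see also
\cite{Ito3}). Neither result applies to one point on an abelian variety.

We show that for type $(1,\dots,1,d)$ the defect is bounded by a constant
depending only on the dimension. This is a special case of an estimate for
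arbitrary types:

\begin{introthm}\label{main}
   Let $(A,L)$ be a very general polarized abelian variety of dimension
   $g\ge2$ and type $(d_1,\dots,d_g)$.

   {\rm(a)} One has
   $$
      \eps(A,L)^g\ \ge\
      \left(1-\binom g2\,
      \frac{\min\{d_{g-1},\sqrt[g]{L^g}\,\}}{d_g}\right)L^g .
   $$

   {\rm(b)} In particular, if the type is $(1,\dots,1,d)$, then
   $$
      g!\left(d-\binom g2\right)\ \le\ \eps(A,L)^g\ \le\ g!\,d .
   $$
\end{introthm}

For example, a very general threefold of type $(1,1,d)$ has
$6d-18\le\eps(A,L)^3\le 6d$, whereas $(B)$ gives $\eps(A,L)^3\ge 3d/16$. Part
(b) is stronger than $(B)$ for every $d>\binom g2$. It also implies
$$
   0\ \le\ \sqrt[g]{L^g}-\eps(A,L)\ \le\
   \binom g2\sqrt[g]{g!}\;d^{-(g-1)/g},
$$
so that even the \emph{difference} between the Seshadri constant and its upper
bound tends to zero as $d\to\infty$. For a general type the factor in front of
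$L^g$ in (a) is at least $1-\binom g2(g!\,d_1/d_g)^{1/g}$. Hence in each
dimension (a) improves on $(B)$ for all but finitely many primitive types.

For surfaces, boundedness of the defect is the best that one can ask for.
Indeed, when $2d+1$ is a square, Bauer and Szemberg \cite[Theorem A.1]{Bau}
found that the very general surface of type $(1,d)$ has defect $2d/(2d+1)$,
while Theorem \ref{main} gives the upper bound $2$. For $g\ge3$ one would like
to know whether the defect vanishes apart from a few exceptional types. We are
not able to decide this. Note also that Theorem \ref{main} gives nothing when
$d_g/d_1$ is small, and in particular for principal polarizations.

As usual, a bound on the Seshadri constant has consequences for the linear
series $|L|$ itself:

\begin{introcor}\label{introjets}
   Let $p\ge0$ be an integer, and suppose that
   $$
      d>\frac{(g+p)^g}{g!}+\binom g2 .
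   $$
   Then for the generic $(A,L)$ of type $(1,\dots,1,d)$ the series $|L|$
   separates $p$-jets at every point of $A$.
\end{introcor}

Separation of $p$-jets requires $d\ge\binom{g+p}{g}$, so for fixed $g$ this
condition is asymptotically sharp as $p\to\infty$.

The proof of Theorem \ref{main} does not use period lengths. We let $A$
degenerate to an extension of an elliptic curve by a torus of dimension $g-1$,
as Debarre, Hulek and Spandaw \cite{DHS} did in their work on very ampleness.
We express jets through values of polynomials at lattice points, a device
familiar from Dumnicki \cite{Dum} and from the recent work on Nagata's
conjecture (see \cite{Ito3}). In the limit, the conditions imposed by one fat
point break up into many interpolation problems on the elliptic curve. The
difficulty is to weight the Fourier coefficients so that the conditions are
shared almost evenly among these problems. Our main idea is to read off such
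weights from an auxiliary series with a point of high multiplicity, which
exists by a dimension count. The weights then work by convexity, except where
they are constant in a rational direction. A linear algebra argument shows that
at most $\binom g2$ such directions affect any one interpolation problem.

\medskip\noindent
\emph{Notation and Conventions.} The ground field is $\bbC$. We write
$D=\diag(d_1,\dots,d_g)$, where $d_i\mid d_{i+1}$, and denote by $\mathcal A_D$
the moduli space of polarized abelian varieties of this type. \emph{Generic}
refers to a non-empty Zariski open subset of $\mathcal A_D$, and \emph{very
general} to a countable intersection of such subsets. For a quadratic form $Q$
we denote by $Q(u,v)$ the symmetric bilinear form with $Q(u,u)=Q(u)$. Finally,
$a_+=\max\{a,0\}$.


\section{Jets of degenerating theta functions}

In this section we prove Theorem \ref{main}, using a combinatorial statement
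whose proof is postponed to Section \ref{weights}. Throughout we put
$$
   r=g-1,\qquad \Gamma=d_1\bbZ\times\dots\times d_r\bbZ\subset\bbZ^r,
$$
and we fix $\alpha\in\bbR^r$ such that $1,\alpha_1,\dots,\alpha_r$ are linearly
independent over $\bbQ$.

\begin{theorem}\label{precise}
   Let $t_0$ be the supremum of the numbers $t>0$ satisfying
   \begin{equation}\label{cond}
      \frac{t^g}{g!\,d_1\cdots d_r}+\binom g2\min\{d_r,t\}<d_g .
   \end{equation}
   Then for every $t<t_0$ the generic $(A,L)\in\mathcal A_D$ has $\eps(A,L)>t$.
   Consequently the very general one has $\eps(A,L)\ge t_0$.
\end{theorem}

The left-hand side of \eqref{cond} is continuous and increasing in $t$, so
$$
   t_0^g=\left(1-\binom g2\frac{\min\{d_r,t_0\}}{d_g}\right)L^g .
$$
In particular $t_0\le\sqrt[g]{L^g}$, and Theorem \ref{main} follows.

We will detect the Seshadri constant by the volume function. By a theorem of
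Fujita \cite[Theorem 2.3]{Fuj}, which rests on \cite{dFKL}, one has
\begin{equation}\label{fujita}
   \vol(\phi^*L-tE)\ge L^g-t^g\qquad\text{for all }t\ge0,
\end{equation}
and $\eps(A,L)$ is the largest number $a$ such that equality holds for all
$t\in[0,a]$.

For a Laurent polynomial $h=\sum_{x\in\bbZ^r}h(x)X^x$ let $\supp h$ be the set
of $x$ with $h(x)\ne0$, and let $\mult h$ be the order of vanishing of $h$ at
$(1,\dots,1)$. Applying the operators $X_i\,\partial/\partial X_i$ one sees that
\begin{equation}\label{moments}
   \mult h\ge j\iff
   \sum_x h(x)P(x)=0\ \text{ for all polynomials $P$ of degree}<j .
\end{equation}
The weights mentioned in the introduction are provided by the following
statement.

\begin{proposition}\label{key}
   Let $t>0$ be a rational number satisfying \eqref{cond}. Then there exist
   \begin{itemize}
   \item a positive definite quadratic form $Q$ on $\bbR^r$ and a continuous
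      function $w:\bbR^r\to\bbR$ such that $w-Q$ is $\Gamma$-periodic,
   \item a $\Gamma$-invariant set $\Sigma\subset\bbR^r$ which is a locally
      finite union of polytopes of dimension $r-1$,
   \item positive integers $k$ and $c$ with $kt\in\bbZ$,
   \end{itemize}
   with the following property. For every positive multiple $K$ of $k$ one can
   attach to each $x\in\bbZ^r\setminus K\Sigma$ a Laurent polynomial $H_x$ such
   that for all these $x$:
   \begin{itemize}
   \item[\rm(i)] $H_x(x)\ne0$, and $w(y/K)<w(x/K)$ for all $y\in\supp H_x$
      other than $x$;
   \item[\rm(ii)] $\displaystyle
      \sum_{\lambda\in\Gamma}\bigl(Kt-c-\mult H_{x+K\lambda}\bigr)_+<Kd_g$.
   \end{itemize}
\end{proposition}

\begin{proof}[Proof of Theorem \ref{precise}]
   For $\tau$ in the Siegel upper half space $\siegel_g$ let $(A_\tau,L_\tau)$
   be the polarized abelian variety of type $D$ with period matrix
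   $(D\tau D,D)$. After the linear change of coordinates $D^{-1}$ we have
   $A_\tau=\bbC^g/(\tau D\bbZ^g+\bbZ^g)$. For a suitable line bundle $L_\tau$
   representing the polarization, the sections of $KL_\tau$ are the theta
   functions
   $$
      \theta(z)=\sum_{n\in\bbZ^g}a_n
      \exp\Bigl(\frac{\pi i}{K}\,{}^tn\tau n+2\pi i\,n\cdot z\Bigr),
   $$
   where $a_n$ depends only on $n$ modulo $KD\bbZ^g$ (cf.\ \cite[Chapters 3
   and 8]{BL}).

   Fix a rational $t$ with $0<t<t_0$ and take the data of Proposition
   \ref{key}. Let $K$ be a multiple of $k$ such that $M=Kt-c$ is positive, and
   consider the jet map at the origin
   $$
      J_{K,\tau}:H^0(A_\tau,KL_\tau)\longrightarrow
      \mathcal O_{A_\tau,0}/\mathfrak m_0^M .
   $$
   We claim that there is a constant $C$, independent of $K$, such that for
   each $K$ some $\tau$ satisfies
   \begin{equation}\label{rankclaim}
      \rank J_{K,\tau}\ge\binom{M+g-1}{g}-CK^{g-1}.
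   \end{equation}

   \smallskip\noindent\emph{The degeneration.}
   Identify $Q$ with its symmetric matrix, and for $0<q<1$ take
   $$
      \tau=\begin{pmatrix}\frac{\log q}{\pi i}\,Q&\alpha\\
      {}^t\alpha& i\end{pmatrix}\in\siegel_g .
   $$
   Writing $z=(z',\zeta)\in\bbC^r\times\bbC$ we obtain
   $$
      \theta(z)=\sum_{x\in\bbZ^r}q^{Q(x)/K}\,e^{2\pi i\,x\cdot z'}
      f_x\Bigl(\zeta+\frac{\alpha\cdot x}{K}\Bigr),
      \qquad
      f_x(\zeta)=\sum_{\nu\in\bbZ}a_{(x,\nu)}\,
      e^{-\pi\nu^2/K+2\pi i\nu\zeta}.
   $$
   Each $f_x$ lies in the space $\Theta$ of sections of a fixed line bundle of
   degree $Kd_g$ on the elliptic curve $B=\bbC/(\bbZ+id_g\bbZ)$. In this way
   $H^0(A_\tau,KL_\tau)$ is identified with the space $\mathcal F$ of all
   families $(f_x)_{x\in\bbZ^r}$ in $\Theta$ which depend only on $x$ modulo
   $K\Gamma$.

   Let $\mathcal P$ be the space of polynomials $P(x,T)=\sum_jP_j(x)T^j$ in
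   $r+1$ variables of total degree less than $M$. We let $P$ act on $\theta$ as
   the operator $P(\frac1{2\pi i}\partial_{z'},\partial_\zeta)$, followed by
   evaluation at $0$. This identifies $\mathcal P$ with the dual of the target
   of $J_{K,\tau}$. Now put $V(x)=Kw(x/K)$. Since $V-Q/K$ is
   $K\Gamma$-periodic, multiplying each $f_x$ by $q^{V(x)-Q(x)/K}$ is an
   automorphism of $\mathcal F$. So the rank of $J_{K,\tau}$ equals the rank of
   the pairing
   \begin{equation}\label{pairing}
      \mathcal P\times\mathcal F\to\bbC,\qquad
      (P,f)\longmapsto\sum_{x\in\bbZ^r}q^{V(x)}
      \sum_jP_j(x)\,f_x^{(j)}\Bigl(\frac{\alpha\cdot x}{K}\Bigr).
   \end{equation}

   For $P\ne0$ let $v(P)$ be the least value of $V(x)$ among the $x\in\bbZ^r$
   with $P(x,T)\ne0$ in $\bbC[T]$. Define
   $\init(P)\in\bigoplus_{x\in\bbZ^r}\bbC[T]$ to have the component $P(x,T)$ if
   $V(x)=v(P)$, and the component $0$ otherwise. Choose a basis of $\mathcal P$
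   adapted to the filtration by $v$. The initial parts of its members are
   linearly independent, so they span a space $I$ of dimension
   $\dim\mathcal P=\binom{M+g-1}{g}$.

   Divide each basis vector $P$ by $q^{v(P)}$ and let $q\to0$. The function $V$
   grows quadratically and the $f_x^{(j)}$ are bounded on $\bbR$. Hence the
   matrix of \eqref{pairing} converges to the matrix of the pairing
   \begin{equation}\label{limit}
      I\times\mathcal F\to\bbC,\qquad
      \bigl((p_x),(f_x)\bigr)\longmapsto
      \sum_x\bigl(p_x(\partial_\zeta)f_x\bigr)
      \Bigl(\frac{\alpha\cdot x}{K}\Bigr).
   \end{equation}
   By semicontinuity of the rank, \eqref{rankclaim} will hold for small $q$ once
   we show that the kernel $I_0\subset I$ of \eqref{limit} has dimension at most
   $CK^{g-1}$.

   \smallskip\noindent\emph{The kernel of the limit.}
   For $x\in\bbZ^r\setminus K\Sigma$ put $\delta(x)=(M-\mult H_x)_+$. We assert
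   that
   \begin{equation}\label{degree}
      \deg p_x<\delta(x)\qquad\text{for all }(p_x)\in I,\quad x\notin K\Sigma,
   \end{equation}
   where $\deg0=-\infty$. It suffices to check this for $\init(P)$ and for $x$
   with $V(x)=v(P)$. If $j\ge\delta(x)$, then $\deg P_j<M-j\le\mult H_x$, so
   $\sum_yH_x(y)P_j(y)=0$ by \eqref{moments}. By (i), every $y\ne x$ in
   $\supp H_x$ has $V(y)<v(P)$ and hence $P_j(y)=0$. As $H_x(x)\ne0$, we get
   $P_j(x)=0$. This proves \eqref{degree}.

   Let now $(p_x)\in I_0$ and $x\notin K\Sigma$. Testing against families
   supported on $x+K\Gamma$ gives
   $$
      \sum_{\lambda\in\Gamma}\bigl(p_{x+K\lambda}(\partial_\zeta)f\bigr)
      (\zeta_\lambda)=0\quad\text{for all }f\in\Theta,
      \qquad\text{where }
      \zeta_\lambda=\frac{\alpha\cdot x}{K}+\alpha\cdot\lambda .
   $$
   By the choice of $\alpha$ the points $\zeta_\lambda$ are distinct on $B$. By
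   (ii) the divisor $\sum_\lambda\delta(x+K\lambda)[\zeta_\lambda]$ has degree
   less than $Kd_g$, so by Riemann--Roch it imposes independent conditions on
   $\Theta$. In view of \eqref{degree}, all $p_{x+K\lambda}$ vanish. Thus the
   elements of $I_0$ are supported on $K\Sigma$.

   On the other hand, a non-zero $P\in\mathcal P$ has $P(x,T)\ne0$ for some
   $x\in\{0,\dots,M-1\}^r$. Since $M\le Kt$, the elements of $I$ are therefore
   supported on $K\Omega$, where
   $$
      \Omega=\bigl\{u\in\bbR^r\bigm| w(u)\le\max\nolimits_{[0,t]^r}w\bigr\}
   $$
   is compact and independent of $K$. The bounded set $\Sigma\cap\Omega$ lies in
   finitely many hyperplanes, so $K(\Sigma\cap\Omega)$ contains $O(K^{r-1})$
   lattice points. Hence $\dim I_0\le M\cdot O(K^{r-1})=O(K^{g-1})$, and
   \eqref{rankclaim} is proved.

   \smallskip\noindent\emph{Conclusion.}
   The matrix of $J_{K,\tau}$ is holomorphic in $\tau$, so \eqref{rankclaim}
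   holds on a dense open subset of $\siegel_g$. By Baire's theorem there is one
   $\tau$ for which it holds for all rational $t\in(0,t_0)$ and all $K$ as
   above. For this $\tau$ we have
   $$
      h^0(A_\tau,KL_\tau\otimes\mathfrak m_0^{Kt})
      \le\dim\ker J_{K,\tau}\le\frac{L_\tau^g-t^g}{g!}\,K^g+O(K^{g-1}).
   $$
   So equality holds in \eqref{fujita} for all rational $t\in(0,t_0)$, and by
   continuity of the volume for all $t\in[0,t_0]$. Fujita's theorem gives
   $\eps(A_\tau,L_\tau)\ge t_0$.

   For rational $t>0$ the inequality $\eps(A,L)>t$ says that $\phi^*L-tE$ is
   ample. This is a Zariski open condition on $\mathcal A_D$, as one sees by
   passing to a finite cover that carries a universal family. For $t<t_0$ it is
   satisfied by $(A_\tau,L_\tau)$, and the theorem follows.
\end{proof}

\begin{corollary}
   If $d>(g+p)^g/g!+\binom g2$, then for the generic $(A,L)$ of type
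   $(1,\dots,1,d)$ the series $|L|$ separates $p$-jets at every point.
\end{corollary}

Indeed, the hypothesis says that $t=g+p$ satisfies \eqref{cond}, so the generic
$(A,L)$ has $\eps(A,L)>g+p$. By \cite[Proposition 6.8]{Dem} this inequality
implies that $K_A+L=L$ separates $p$-jets at every point.


\section{Weights from an auxiliary series}\label{weights}

It remains to prove Proposition \ref{key}. We first fix the constants. Choose a
real number $b>d_r$ such that \eqref{cond} remains true with $\min\{b,t\}$ in
place of $\min\{d_r,t\}$. Let $e_1,\dots,e_r$ be the standard basis of
$\bbR^r$, and for a positive definite quadratic form $Q$ consider the
parallelepiped
$$
   \Pi=\bigl\{u\in\bbR^r\bigm| |2Q(u,e_i)|\le d_iQ(e_i)
   \text{ for }1\le i\le r\bigr\}.
$$
For the standard form this is a box with sides $d_i\le d_r$. So we can choose
$Q$, close to the standard form, such that
\begin{itemize}
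\item the projection of $\Pi$ to each coordinate axis has length at most $b$,
   and
\item the numbers $Q(e_i,e_j)$, $i\le j$, are linearly independent over $\bbQ$.
\end{itemize}
For a positive integer $k$ such that $m=kt$ is an integer, let $\ell$ be the
least integer with
\begin{equation}\label{count}
   \ell\,k^rd_1\cdots d_r>\binom{m+g-1}{g},
\end{equation}
and put $\beta=\min\{bk,m\}$. As $k\to\infty$, the ratio $\ell/k$ tends to
$t^g/(g!\,d_1\cdots d_r)$. We may therefore fix $k$ such that
\begin{equation}\label{budget}
   \ell+\binom g2\beta\le kd_g .
\end{equation}

The construction uses two lemmas, which are proved at the end of the section.
The first one records what we learn from the auxiliary series.

\begin{lemma}\label{aux}
   There are a non-empty $k\Gamma$-invariant set $S\subset\bbZ^r$, a function
   $W:S\to\bbR$ such that $W-Q/k$ is non-negative and $k\Gamma$-periodic, and
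   for each $x\in S$ an integer $o(x)\ge0$ and a Laurent polynomial $h_x$, such
   that for all $x\in S$:
   \begin{itemize}
   \item[\rm(a)] $\sum_{\lambda\in\Gamma}o(x+k\lambda)<\ell$;
   \item[\rm(b)] $x\in\supp h_x\subset\{y\in S\mid W(y)\le W(x)\}$ and
      $\mult h_x\ge m-o(x)$.
   \end{itemize}
\end{lemma}

The second one is the source of the constant $\binom g2$. For $z\in\bbR^r$
consider the rational vector space
$$
   R(z)=\{v\in\bbQ^r\mid Q(z,v)=0\}.
$$

\begin{lemma}\label{ties}
   For every $z\in\bbR^r$ one has
   $\displaystyle\sum_{\lambda\in\Gamma}\dim_{\bbQ}R(z+\lambda)
   \le\frac{r(r+1)}2=\binom g2$.
\end{lemma}

\begin{proof}[Proof of Proposition \ref{key}]
   \emph{The function $w$.}
   Let $w$ be the largest convex function on $\bbR^r$ with $w(x/k)\le W(x)/k$
   for all $x\in S$. It is finite because $S$ contains a coset of $k\Gamma$, and
   it satisfies $w\ge Q$. The set of points $(x/k,W(x)/k)$ is invariant under
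   the affine maps
   $(u,a)\mapsto(u+\lambda,\,a+2Q(u,\lambda)+Q(\lambda))$ for
   $\lambda\in\Gamma$. Therefore
   \begin{equation}\label{quasi}
      w(u+\lambda)=w(u)+2Q(u,\lambda)+Q(\lambda),
   \end{equation}
   that is, $w-Q$ is $\Gamma$-periodic.

   Since $w$ grows quadratically and $S$ is discrete, the maximal domains on
   which $w$ is affine form a locally finite $\Gamma$-invariant decomposition of
   $\bbR^r$ into $r$-dimensional compact convex polytopes (a weighted Delaunay
   decomposition). We call them \emph{cells}. Every vertex of a cell has the
   form $x/k$ with $x\in S$ and $w(x/k)=W(x)/k$. Let $\Sigma$ be the union of
   the boundaries of the cells, and let $c$ be $m$ times the largest number of
   vertices of a cell.

   Write the linear part of $w$ on a cell $\sigma$ as $2Q(z_\sigma,\,\cdot\,)$
   with $z_\sigma\in\bbR^r$, and put $\rho(\sigma)=\dim R(z_\sigma)$. By
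   \eqref{quasi} we have $z_{\sigma+\lambda}=z_\sigma+\lambda$, so Lemma
   \ref{ties} gives
   \begin{equation}\label{sumrho}
      \sum_{\lambda\in\Gamma}\rho(\sigma+\lambda)\le\binom g2 .
   \end{equation}
   For $u\in\sigma$ and $\lambda\in\Gamma$, convexity gives
   $w(u+\lambda)\ge w(u)+2Q(z_\sigma,\lambda)$. Together with \eqref{quasi} this
   yields $2Q(u-z_\sigma,\lambda)+Q(\lambda)\ge0$. Taking $\lambda=\pm d_ie_i$
   we find $\sigma\subset z_\sigma+\Pi$. So the projection of $\sigma$ to each
   coordinate axis has length at most $b$.

   \smallskip\noindent\emph{Polynomials at the vertices.}
   Let $x/k$ be a vertex of a cell $\sigma$, and set
   $$
      Y=\{y\in\bbZ^r\cap k\sigma\mid y\ne x,\ w(y/k)=w(x/k)\}
      \subset x+R(z_\sigma).
   $$
   We claim that there is a Laurent polynomial $h_{x,\sigma}$ with
   \begin{equation}\label{vertex}
      x\in\supp h_{x,\sigma}\subset\supp h_x\setminus Y,\qquad
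      \mult h_{x,\sigma}\ge m-o(x)-\beta\rho(\sigma).
   \end{equation}
   If $\rho(\sigma)=0$, then $Y$ is empty and we take $h_x$. If $\rho(\sigma)>0$
   and $\beta=m$, we take the monomial $X^x$. In the remaining case $\beta=bk$,
   choose a set $J$ of $\rho(\sigma)$ coordinates such that the projection
   $R(z_\sigma)\to\bbQ^J$ is injective, and put
   $$
      G(y)=\prod_{i\in J}\prod_a(y_i-a),
   $$
   where $a$ runs through the integers other than $x_i$ in the $i$-th projection
   of $k\sigma$. Then $G(x)\ne0$, $G$ vanishes on $Y$, and
   $\deg G\le bk\rho(\sigma)$. By \eqref{moments} the Laurent polynomial with
   coefficients $h_{x,\sigma}(y)=G(y)h_x(y)$ satisfies \eqref{vertex}.

   For later use note that every $y\in\supp h_{x,\sigma}$ has
   \begin{equation}\label{below}
      w(y/k)\le W(y)/k\le W(x)/k=w(x/k).
   \end{equation}

   \smallskip\noindent\emph{The polynomials $H_x$.}
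   Let $K=Nk$ and $x\in\bbZ^r\setminus K\Sigma$. Then $x/K$ lies in the interior
   of a cell $\sigma$. Let $x^1/k,\dots,x^s/k$ be the vertices of $\sigma$, and
   write
   $$
      \frac xK=\sum_{i=1}^s\mu_i\,\frac{x^i}k
      \qquad\text{with }\mu_i>0,\quad\sum_{i=1}^s\mu_i=1 .
   $$
   We choose the $\mu_i$ once for each class modulo $K\Gamma$: for $x+K\lambda$
   we use the cell $\sigma+\lambda$, the vertices $(x^i+k\lambda)/k$, and the
   same numbers $\mu_i$. Put
   $$
      N_i=\lceil N\mu_i\rceil-1\ge0,\qquad N_0=N-\sum_{i=1}^sN_i,\qquad
      x^0=x-\sum_{i=1}^sN_ix^i=\sum_{i=1}^s(N\mu_i-N_i)x^i .
   $$
   Since $0<N\mu_i-N_i\le1$, we have $1\le N_0\le s$, and $u_0=x^0/(N_0k)$ is an
   interior point of $\sigma$. Define
   $$
      H_x=X^{x^0}\prod_{i=1}^s\bigl(h_{x^i,\sigma}\bigr)^{N_i}.
   $$

   To verify (i), expand this product. A term has exponent
   $y=x^0+\sum_{i}\sum_{\nu=1}^{N_i}y^{i\nu}$ with
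   $y^{i\nu}\in\supp h_{x^i,\sigma}$. Using convexity, then \eqref{below}, and
   then the fact that $w$ is affine on $\sigma$, we get
   $$
      N\,w(y/K)\le N_0\,w(u_0)+\sum_{i,\nu}w(y^{i\nu}/k)
      \le N_0\,w(u_0)+\sum_{i=1}^sN_i\,w(x^i/k)=N\,w(x/K).
   $$
   Suppose that equality holds throughout. By the first equality, an affine
   function supporting $w$ at $y/K$ agrees with $w$ at $u_0$ and at all
   $y^{i\nu}/k$. As $u_0$ is interior to $\sigma$, this function is the affine
   extension of $w|_\sigma$, and so all $y^{i\nu}/k$ lie in $\sigma$. By the
   second equality, $w(y^{i\nu}/k)=w(x^i/k)$. Now \eqref{vertex} forces
   $y^{i\nu}=x^i$ for all $i$ and $\nu$. Thus exactly one term of the expansion
   has $w(y/K)\ge w(x/K)$. Its exponent is $x$ and its coefficient is non-zero,
   which proves (i).

   As for (ii), we have $m\sum_{i=1}^sN_i=Kt-N_0m\ge Kt-c$. Multiplicities add
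   under products, so \eqref{vertex} gives
   $$
      (Kt-c-\mult H_x)_+\le\sum_{i=1}^sN_i\bigl(o(x^i)+\beta\rho(\sigma)\bigr).
   $$
   We sum this over the translates $x+K\lambda$ and apply Lemma \ref{aux}(a),
   \eqref{sumrho} and \eqref{budget}. The result is
   $$
      \sum_{\lambda\in\Gamma}(Kt-c-\mult H_{x+K\lambda})_+
      \le\sum_{i=1}^sN_i\left(\ell+\binom g2\beta\right)
      \le(N-1)\,kd_g<Kd_g ,
   $$
   as required.
\end{proof}

We turn to the two lemmas. In the first one the elliptic curve is replaced by
the affine line, and its theta functions by polynomials of degree less than
$\ell$.

\begin{proof}[Proof of Lemma \ref{aux}]
   Consider families $(f_x)_{x\in\bbZ^r}$ of polynomials in one variable of
   degree less than $\ell$, depending only on $x$ modulo $k\Gamma$. They form a
   space of dimension $\ell k^rd_1\cdots d_r$. For $0<q<1$ require the series
   $\sum_xq^{Q(x)/k}e^{2\pi i\,x\cdot z'}f_x(\zeta+\alpha\cdot x)$ to vanish to
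   order at least $m$ at the origin of $\bbC^g$. Explicitly, this means that
   \begin{equation}\label{auxeq}
      \sum_{y\in\bbZ^r}q^{Q(y)/k}P(y)\,f_y^{(j)}(\alpha\cdot y)=0
      \qquad\text{whenever }\deg P+j<m .
   \end{equation}
   These are $\binom{m+g-1}g$ linear conditions, so by \eqref{count} there is a
   non-zero solution $(f_{x,q})$. Fix a norm on the polynomials of degree less
   than $\ell$, and scale the solution so that $\max_x\|f_{x,q}\|=1$. Write
   $$
      f_{x,q}=q^{\psi_q(x)}\bar f_{x,q}
      \qquad\text{with }\psi_q(x)\in[0,\infty],\quad\|\bar f_{x,q}\|=1,
   $$
   where $\psi_q(x)$ and $\bar f_{x,q}$ depend only on $x$ modulo $k\Gamma$.
   There are finitely many classes, so along a suitable sequence $q\to0$ we have
   $\psi_q(x)\to\psi(x)\in[0,\infty]$ and $\bar f_{x,q}\to\bar f_x\ne0$ for all
   $x$.

   Let $S=\{x\mid\psi(x)<\infty\}$. This set is non-empty, since
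   $\min_x\psi_q(x)=0$ for every $q$. For $x\in S$ put $W(x)=Q(x)/k+\psi(x)$,
   and let $o(x)$ be the order of vanishing of $\bar f_x$ at $\alpha\cdot x$.
   The points $\alpha\cdot(x+k\lambda)$ are distinct, and
   $\bar f_{x+k\lambda}=\bar f_x$ is a non-zero polynomial of degree less than
   $\ell$. This gives (a).

   For (b), fix $x\in S$ and put $j=o(x)$. If $j\ge m$, take $h_x=X^x$.
   Otherwise consider the finite set
   $$
      F=\{y\in S\mid y\ne x,\ W(y)\le W(x)\},
   $$
   and let $P$ be a polynomial of degree less than $m-j$ that vanishes on $F$.
   Divide \eqref{auxeq} by $q^{Q(x)/k+\psi_q(x)}$. For $y\notin F\cup\{x\}$ the
   $y$-th term becomes
   $$
      q^{\,Q(y)/k+\psi_q(y)-Q(x)/k-\psi_q(x)}\,
      P(y)\,\bar f_{y,q}^{(j)}(\alpha\cdot y).
   $$
   The exponent of $q$ has a positive, possibly infinite, limit. For small $q$
   it is at least $Q(y)/(2k)$ for all $y$ outside a fixed finite set. The
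   remaining factors grow at most polynomially in $y$, uniformly in $q$. So the
   sum of these terms tends to zero, and in the limit we obtain
   $P(x)\bar f_x^{(j)}(\alpha\cdot x)=0$. By the choice of $j$ this means
   $P(x)=0$.

   Hence, on polynomials of degree less than $m-j$, evaluation at $x$ is a
   linear combination of the evaluations at the points of $F$, say with
   coefficients $\gamma_y$. By \eqref{moments}, the Laurent polynomial
   $h_x=X^x-\sum_{y\in F}\gamma_yX^y$ satisfies (b).
\end{proof}

\begin{proof}[Proof of Lemma \ref{ties}]
   Let $U=\bbQ^r$; all tensor products are taken over $\bbQ$. Choose a basis of
   each $R(z+\lambda)$, and list all the basis vectors as $v_i$, with
   corresponding lattice vectors $\lambda_i$. Thus
   $Q(z,v_i)=-Q(\lambda_i,v_i)$. The symmetric tensors in $U\otimes U$ form a
   space of dimension $r(r+1)/2$, so it is enough to show that the tensors
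   $v_i\otimes v_i$ are linearly independent.

   Suppose not, and take a relation $\sum_i\gamma_i\,v_i\otimes v_i=0$ among a
   minimal dependent subfamily, with all $\gamma_i\ne0$. Applying the
   $\bbQ$-linear map $Q(z,\,\cdot\,):U\to\bbR$ to the second factor gives
   $$
      \sum_i\gamma_i\,v_i\otimes Q(v_i,\lambda_i)=0
      \qquad\text{in }U\otimes\bbR .
   $$
   By the choice of $Q$, the map $\Sym^2U\to\bbR$, $u\cdot v\mapsto Q(u,v)$, is
   injective. Therefore $\sum_i\gamma_i\,v_i\otimes(v_i\cdot\lambda_i)=0$ in
   $U\otimes\Sym^2U$. This says that the tensor
   $$
      \sum_i\gamma_i\,v_i\otimes v_i\otimes\lambda_i\in U\otimes U\otimes U
   $$
   is skew-symmetric in its last two factors. It is also symmetric in its first
   two factors. The product of these two transpositions has order three and acts
   on the tensor by $-1$, so the tensor is zero (this is the classical braid
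   lemma).

   It follows that $\sum_i\gamma_i\,\xi(\lambda_i)\,v_i\otimes v_i=0$ for every
   linear form $\xi$ on $U$. By minimality this relation is proportional to the
   original one, so all the $\lambda_i$ in the subfamily coincide. But then its
   vectors $v_i$ belong to a basis of a single space $R(z+\lambda)$, and the
   tensors $v_i\otimes v_i$ are linearly independent. This is a contradiction.
\end{proof}

\begin{remark}
   The only loss in the argument that does not disappear in the limit comes from
   replacing $h_x$ by $h_{x,\sigma}$ in the cells with $\rho(\sigma)>0$. Some
   loss is unavoidable in an argument that includes the case $g=2$, since by
   \cite[Theorem A.1]{Bau} every abelian surface of type $(1,d)$ has positive
   defect unless $2d$ is a square.
\end{remark}


\end{document}
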